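# Integral points on orbits of forms and on the complement of the discriminant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hassett and Tschinkel proved that the orbit closure of a generic binary form of degree $d$ has log Fujita invariant $2/d$. We prove that for every nonsingular form of degree $d\ge3$ in any number $m$ of variables this invariant is $m(m-1)/d$, and we prove the matching asymptotic formula for integral points. We also prove an upper bound that is uniform in the orbit. It follows that the Hassett–Tschinkel counting conjecture holds for the whole complement of the discriminant, for all $m$ and $d$ and over every number field.

## 1. Introduction

Fix $m\ge2$ and $d\ge3$, and put
$$\alpha=\frac{m(m-1)}{d}.$$
Let $V$ be the space of forms of degree $d$ in $m$ variables, $N=\dim V$, and $\Delta$ the discriminant. Put $U=\mathbb P(V)\setminus\{\Delta=0\}$ and $L=\mathcal O(1)$. The group $G=\mathrm{PGL}_m$ acts by $f\mapsto f\circ h$. For nonsingular $f$, let $X_f\subset\mathbb P(V)$ be the closure of the orbit of $[f]$, and let $D_f=X_f\setminus U$.

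Following [HT], for a pair $(X,D)$ set
$$a(L,D)=\inf\{t:\ K_Y+D_Y+tL\text{ is pseudoeffective}\},$$
where $Y\to X$ is a log resolution and $D_Y$ is the reduced preimage of $D$. Conjecture 1.6 of [HT] predicts $O(B^{a(L,D)+\varepsilon})$ integral points of height at most $B$ on a dense open set. In the log Fano case it also predicts $\gg B^{a(L,D)-\varepsilon}$ points, after enlarging the field and the set of places.

### Previous results

* For $m=2$, Hassett and Tschinkel proved $a(L,D_f)=2/d$ for generic $f$, and $a(L,\Delta)=2/d$ [HT, Theorems 2.1 and 4.2].
* For $m=2$, Duke, Rudnick and Sarnak [DRS] obtained the asymptotic $cB^{2/d}$ for an $\mathrm{SL}_2(\mathbb Z)$-orbit. Tanimoto and Tanis [TT] obtained $cB^{2/d}(\log B)^{|S|-1}$ for the $S$-integral points of $X_f$, for general $f$ of degree $d\ge5$.
* General theorems [BO, CLT, GN], [TT, §5] compare such counts with volumes and express volume growth through a resolution of singularities. They do not evaluate the exponents for forms in $m\ge3$ variables.
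* Ellenberg, Lawrence and Venkatesh [ELV] showed that the integral forms of fixed nonzero discriminant and height at most $B$ lie in $O(B^\varepsilon)$ orbits. This bounds the number of orbits but not the number of forms.

### New results

**Theorem 1.**

(a) For every nonsingular complex form $f$ we have $a(L,D_f)=\alpha$. Moreover, $K_Y+D_Y+\alpha L$ has Iitaka dimension $0$.

(b) For the pair $(\mathbb P(V),\Delta)$ we have $a(L,\Delta)=\alpha$.

Let $F$ be a number field, $S$ a set of $s<\infty$ places containing the archimedean ones, and $\mathfrak o$ the ring of $S$-integers. Write $\|\cdot\|_v$ for the maximum of the normalized absolute values of the coordinates, and put $H([f])=\prod_v\|f\|_v$.

**Theorem 2.**

(a) For every $[f]\in U(\mathfrak o)$ there is $c>0$ such that
$$\#\{x\in U(\mathfrak o)\cap X_f:\ H(x)\le B\}\sim cB^\alpha(\log B)^{s-1}.$$

(b) Let $f\in V(\mathbb Z)$ be nonsingular. The number of forms that are $\mathrm{SL}_m(\mathbb Z)$-equivalent to $f$ and have coefficients bounded by $B$ is $c_fB^\alpha+O_f(B^{\alpha-\delta})$ for some $\delta>0$. Here
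$$c_f=\frac{\mu_0\{h\in \mathrm{Mat}_m(\mathbb R):\ \det h=0,\ \|f\circ h\|\le1\}}{|\mathrm{Stab}_{\mathrm{SL}_m(\mathbb Z)}f|\;\zeta(2)\cdots\zeta(m)}\in(0,\infty),$$
and $\mu_0$ is the Leray measure $dh/d(\det h)$.

**Theorem 3.** Let $\varepsilon>0$.

(a) Uniformly for all $[f]\in U(F)$ and $B\ge2$,
$$\#\{\gamma\in G(\mathfrak o):\ H([f\circ\gamma])\le B\}\ll_{m,d,F,S,\varepsilon}B^{\alpha+\varepsilon}.$$

(b) If $U(\mathfrak o)\ne\emptyset$, then for large $B$,
$$B^\alpha(\log B)^{s-1}\ll\#\{x\in U(\mathfrak o):\ H(x)\le B\}\ll B^{\alpha+\varepsilon}.$$

The Fermat form lies in $U(\mathfrak o)$ as soon as $d\in\mathfrak o^\times$. Thus both bounds of the Hassett–Tschinkel conjecture hold for every $(X_f,D_f)$ and for $(\mathbb P(V),\Delta)$, with no exceptional set. Theorems 2(b) and 3(b) give the following concrete consequence.

**Corollary.** If the integer $D\ne0$ is the discriminant of some $f\in V(\mathbb Z)$, then for large $B$,
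$$B^{m(m-1)/d}\ll\#\{f\in V(\mathbb Z):\ \Delta(f)=D,\ \|f\|\le B\}\ll_{D,\varepsilon}B^{m(m-1)/d+\varepsilon}.$$

To my knowledge these results are new for $m\ge3$. We do not compute full effective cones, and we construct no explicit resolution. Instead we prove one measure estimate on the flag variety (§3). It controls the large matrices $h$ for which $f\circ h$ is small because of cancellation.

## 2. Two standard facts

**(F1)** Nonsingular forms are stable. Hence the morphism $G\times U\to U\times U$, $(h,[f])\mapsto([f],[f\circ h])$, is finite [MFK, Proposition 4.2, Corollary 2.5]; see also [ELV, §3]. In particular, stabilizers are finite, orbits are closed in $U$, and $G\to X_f\setminus D_f$ is finite étale.

**(F2)** Suppose $p:(Y',D')\to(Y,D)$ is a morphism of simple normal crossings (snc) compactifications that extends a finite étale cover of the interiors. Then
$$K_{Y'}+D'=p^*(K_Y+D)+E,\qquad E\ge0,\quad p_*E=0.$$
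Hence $a(L,\cdot)$ is unchanged by such covers and is independent of the compactification.

## 3. The basic estimate

Let $\Bbbk$ be a local field of characteristic zero, with its normalized absolute value. For $\mathbb C$ this is the square of the usual one. Let $K$ be the standard maximal compact subgroup of $\mathrm{GL}_m(\Bbbk)$. Fix a nonsingular $f\in V(\Bbbk)$.

Write a matrix as $h=k\sigma k'$ with $k,k'\in K$ and $\sigma=\mathrm{diag}(\sigma_i)$, where the numbers $t_i=\log|\sigma_i|$ satisfy $t_1\ge\dots\ge t_m$. For $h$ of rank at least $m-1$, put
$$R(h)=\max_{i<m}|t_i|=\max(t_1,-t_{m-1}).$$
For invertible $h$, put
$$\Sigma(t)=\sum_{i\le j}\big((d-1)t_i+t_j\big)_+,\qquad x_+=\max(x,0).$$

**Lemma 4.** For fixed $r>0$, and uniformly in invertible $\sigma$,
$$\mathrm{vol}\{k\in K:\ \|f\circ(k\sigma)\|\le r\}\ll e^{-\Sigma(t)}.$$

*Proof.* Let $E_i(k)$ be the span of the first $i$ columns of $k$. If $y_i\in E_i(k)$ is bounded, then $\|(k\sigma)^{-1}y_i\|\ll e^{-t_i}$. So if $\|f\circ(k\sigma)\|\le r$, the chain rule gives
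$$|df_{y_i}(y_j)|\ll e^{-(d-1)t_i-t_j}\qquad(i\le j).\tag{1}$$
We show that these conditions are independent near every flag $E_\bullet$.

The covectors $df_u$, for $u\in E_i$, span a space of dimension at least $i$. Otherwise the partial derivatives of $f$, restricted to $E_i$, would be linear combinations of fewer than $i$ forms in $i$ variables. They would then have a nontrivial common zero over $\bar\Bbbk$, contradicting nonsingularity.

We can therefore choose inductively $u_i\in E_i\setminus E_{i-1}$ such that $df_{u_1},\dots,df_{u_m}$ are linearly independent. Consider the map
$$(y_1,\dots,y_m)\longmapsto\big(df_{y_i}(y_j)\big)_{i\le j}.$$
The block of components with a given $j$ depends only on $y_1,\dots,y_j$. At $u=(u_1,\dots,u_m)$, its derivative in $y_j$ is $(df_{u_1},\dots,df_{u_{j-1}},d\cdot df_{u_j})$, which has rank $j$. The derivative of the whole map is block triangular, so the map is a submersion at $u$. In a small neighbourhood of $u$, the solutions of (1) therefore have measure $\ll e^{-\Sigma(t)}$.

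The map sending a basis to its flag is also a submersion. So the image of Haar measure on this neighbourhood dominates a positive multiple of the $K$-invariant measure near $E_\bullet$. This proves the bound for those $k$ whose flag is near $E_\bullet$. The flag variety is compact, and the lemma follows. ∎

**Lemma 5.** For real numbers $t_1\ge\dots\ge t_m$,
$$\Sigma(t)-2\sum_{i<j}t_i\ \ge\ \tfrac12\max(t_1,-t_{m-1}).$$
Here the sum runs over all pairs $(i,j)$ with $i<j$.

*Proof.* For $i\le j$ we have $((d-1)t_i+t_j)_+\ge(2t_i+t_j)_+$, so we may take $d=3$. Put $p_i=2t_i$ when $t_i>0$, and $q_i=-t_i$ when $t_i\le0$.

The diagonal terms contribute $\frac32\sum p_i$. A pair $i<j$ contributes $(2t_i+t_j)_+-2t_i$, which equals

* $\frac12\min(p_i,p_j)$ if $t_j>0$;
* $-\min(p_i,q_j)$ if $t_i>0\ge t_j$;
* $2\min(q_i,q_j)$ if $t_i\le0$.

For $x>0$ let $b=\#\{i:p_i>x\}$ and $c=\#\{i:q_i>x\}$. The left side of the lemma is the integral over $x>0$ of
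$$\frac{3b}2+\frac{b(b-1)}4-bc+c(c-1)=\frac{(b-2c+1)^2+3b-1}{4}.$$
This is at least $\frac12$ if $b\ge1$, and it equals $c(c-1)$ if $b=0$. So it is always nonnegative, and it is at least $\frac12$ if $b\ge1$ or $c\ge2$. One of these holds whenever $x<\max(t_1,-t_{m-1})$. ∎

On the matrices of rank at least $m-1$, the determinant is a submersion. Let $\mu_\tau=dh/d(\det h)$ be the Leray measure on its fibre over $\tau\in\Bbbk$. Then $\mu_1$ is a Haar measure on $\mathrm{SL}_m(\Bbbk)$, and $\mu_\tau\to\mu_0$ vaguely on this locus as $\tau\to0$.

**Proposition 6.** For every $r>0$,
$$\sup_{\tau\in\Bbbk}\int_{\|f\circ h\|\le r}e^{R(h)/4}\,d\mu_\tau(h)<\infty .$$

*Proof.* For $\tau\ne0$, the measure $\mu_\tau$ is a translate of $\mu_1$ multiplied by
$$|\tau|^{m-1}=\exp\sum_{i<j}(t_i+t_j).$$
In Cartan coordinates, Haar measure has density $\ll\exp\sum_{i<j}(t_i-t_j)$ with respect to $dk\,dk'\,dt_1\cdots dt_{m-1}$. For nonarchimedean $\Bbbk$, $dt_i$ is counting measure. Also $\|f\circ(k\sigma k')\|\asymp\|f\circ(k\sigma)\|$. By Lemmas 4 and 5 the integral is
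$$\ll\int \exp\Big(\frac R4+2\sum_{i<j}t_i-\Sigma(t)\Big)dt_1\cdots dt_{m-1}\le\int e^{-R/4}\,dt_1\cdots dt_{m-1}\ll1 .$$
For $\tau=0$, apply this bound on the open set $\{\|f\circ h\|<2r\}$ and use lower semicontinuity under vague convergence. ∎

## 4. Proof of Theorem 1(a)

As in [AF], we view $h\mapsto[f\circ h]$ as a rational map on $Q=\mathbb P(\mathrm{Mat}_m)$. Let $\mathfrak b$ be its base ideal, generated by the coefficients of $f\circ h$. Let $\mathfrak d=(\det)$, and let $\mathfrak c$ be the ideal of minors of size $m-1$. We write $\mathcal J$ for multiplier ideals [La, Chapter 9].

**Proposition 7.** Let $\beta=1/(8d+16m)$ and $0<\eta<1/(8m)$. Then
$$\mathcal J(\mathfrak d^{1-\eta}\,\mathfrak b^{\alpha+\beta}\,\mathfrak c^{\beta})=\mathcal O_Q.$$

*Proof.* Take $\Bbbk=\mathbb C$. Since $|\det h|\le e^{mR(h)}$, Proposition 6 gives
$$\int_{\|f\circ h\|\le1}e^{R/8}\,d\mu_\tau\ll\min(1,|\tau|^{-1/(8m)}).$$
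Integrating against $|\tau|^{\eta-1}d\tau$ shows that $e^{R/8}|\det h|^{\eta-1}$ is integrable on $\{\|f\circ h\|\le1\}$. Put
$$w(h)=\frac{\|h\|^d}{\|f\circ h\|}\cdot\frac{\|h\|^{m-1}}{\|\wedge^{m-1}h\|}.$$
On the shell $\frac12\le\|f\circ h\|\le1$ we have $w^\beta\ll e^{R/8}$. Hence
$$w(h)^\beta\,|\det h|^{\eta-1}\,\|f\circ h\|^{-\alpha-\eta m/d}$$
is integrable on this shell. It is homogeneous of degree $-m^2$, so by polar coordinates it is integrable on the unit sphere. There $\|f\circ h\|\ll1$, so we may drop $\eta m/d$ from the exponent. This is the integrability condition that defines triviality of the multiplier ideal. ∎

The zero set of $\mathfrak b\mathfrak c$ is a proper closed subset of the irreducible divisor $\{\det=0\}$, and it contains the singular locus of that divisor. Choose a log resolution $\pi:Y\to Q$ of $\mathfrak b\mathfrak c\mathfrak d$ that is an isomorphism outside this set.

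Then $Y$ is an snc compactification of $G$ and maps to $X_f$. Its boundary $D_Y$ consists of the strict transform of $\{\det=0\}$ and the exceptional divisors $E$. Let $A(E)$ be the log discrepancy of $E$ over $Q$, and put
$$\lambda_E=A(E)-\mathrm{ord}_E\,\mathfrak d-\alpha\,\mathrm{ord}_E\,\mathfrak b .$$
Letting $\eta\to0$ in Proposition 7 gives $\lambda_E\ge\beta\,\mathrm{ord}_E(\mathfrak b\mathfrak c)>0$.

On $Y$ we have $L=\pi^*\mathcal O(d)-\sum(\mathrm{ord}_E\,\mathfrak b)E$. Since $-m^2+m+\alpha d=0$,
$$K_Y+D_Y+\alpha L\ \sim_{\mathbb Q}\ \sum_E\lambda_EE .$$
This divisor is effective and $\pi$-exceptional, so it has Iitaka dimension $0$. For $t<\alpha$, the class $\pi_*(K_Y+D_Y+tL)$ has negative degree $(t-\alpha)d$, so $K_Y+D_Y+tL$ is not pseudoeffective. By (F1) and (F2), both conclusions descend to $(X_f,D_f)$. ∎

## 5. Proof of Theorem 2

**Step 1: local volumes.** Put $W(\tau,r)=\mu_\tau\{\|f\circ h\|\le r\}$. Scaling $h$ gives
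$$W(\lambda^m\tau,|\lambda|^dr)=|\lambda|^{\alpha d}\,W(\tau,r).\tag{2}$$
The number $W(0,r)$ is positive, and it is finite by Proposition 6.

The boundary of $\{\|f\circ h\|\le r\}$ is $\mu_0$-null. Indeed, it is empty for nonarchimedean $\Bbbk$, and otherwise $W(0,r)=r^\alpha W(0,1)$ is continuous in $r$. The sets $\{R\le T\}$ are compact, so Proposition 6 also gives tightness. Therefore $W(\tau,r)\to W(0,r)$ as $\tau\to0$.

Let $\mathcal V_\Bbbk(B)=W(1,B)$. This vanishes for small $B$, because $\Delta$ is $\mathrm{SL}_m$-invariant. By (2):

* if $\Bbbk$ is archimedean, then $\mathcal V_\Bbbk(B)\sim W(0,1)B^\alpha$;
* if $\Bbbk$ has residue field of size $q$, then $\mathcal V_\Bbbk(q^{dn+j})\sim W(0,q^j)q^{\alpha dn}$ for $0\le j<d$.

In both cases $\mathcal V_\Bbbk(B)\ll B^\alpha$, and integration by parts gives
$$\int_0^Bx^{-\alpha}\,d\mathcal V_\Bbbk(x)\sim c_\Bbbk\log B,\qquad c_\Bbbk>0.\tag{3}$$

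We also need a tail bound. Split into dyadic ranges of $\|f\circ g\|$, rescale each range to $\|f\circ h\|\asymp1$, and apply Proposition 6. For $T\ge1$ this gives
$$\mu_1\{g:\ \|f\circ g\|\le B,\ \|g\|^d>T\|f\circ g\|\}\ll T^{-1/(4d)}B^\alpha.\tag{4}$$

**Step 2: global volumes.** Let $\mathcal G=\prod_{v\in S}\mathrm{SL}_m(F_v)$, with product measure $\mu$, and let $\Gamma=\mathrm{SL}_m(\mathfrak o)$. Put
$$H_f(g)=\prod_{v\in S}\|f\circ g_v\|_v,\qquad\Omega_B=\{H_f\le B\},\qquad\mathcal V(B)=\mu(\Omega_B).$$
By (3), multiplicative convolution with $d\mathcal V_\Bbbk$ turns an asymptotic $cB^\alpha(\log B)^j$ into $\frac{cc_\Bbbk}{j+1}B^\alpha(\log B)^{j+1}$. Starting from an archimedean place, we obtain
$$\mathcal V(B)\sim cB^\alpha(\log B)^{s-1},\qquad c>0.\tag{5}$$

By (4) and the same convolution, all but a proportion $O(T^{-1/(4d)})$ of $\Omega_B$ satisfies $\|g_v\|_v^d\le T\|f\circ g_v\|_v$ for every $v\in S$. For such $g$ and fixed $T$, the ratio $H_f(ug)/H_f(g)$ tends to $1$ uniformly as $u\to1$. Together with (5) and the invariance of $\mu$, this gives
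$$\limsup_{B\to\infty}\ \sup_{u\in\mathcal N}\frac{\mu(u\Omega_B\,\triangle\,\Omega_B)}{\mathcal V(B)}\longrightarrow0\tag{6}$$
as the neighbourhood $\mathcal N$ of $1$ shrinks.

**Step 3: lattice points.** We use the mixing method of [EM]. Let $\kappa=\mu(\Gamma\backslash\mathcal G)$ and $\mathsf N(B)=\#(\Gamma\cap\Omega_B)$. Take continuous functions $\phi,\psi\ge0$ of integral $1$, compactly supported near $1\in\mathcal G$. Let $\Phi,\Psi$ be their periodizations on $\Gamma\backslash\mathcal G$.

Given $\epsilon>0$, choose $\phi$ so that right multiplication by its support changes $H_f$ by a factor between $e^{-\epsilon}$ and $e^\epsilon$. Unfolding gives
$$\mathsf N(e^{-\epsilon}B)\le\int_{\Omega_B}\Phi(\Gamma g)\,dg\le \mathsf N(e^\epsilon B).$$
Replacing $\Omega_B$ by $u\Omega_B$ changes the integral by at most $\|\Phi\|_\infty\,\mu(u\Omega_B\triangle\Omega_B)$. The average of these translated integrals against $\psi(u)\,du$ is
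$$\int_{\Omega_B}\int_{\Gamma\backslash\mathcal G}\Psi(x)\Phi(xg)\,dx\,dg .$$
The action of $\mathcal G$ on $\Gamma\backslash\mathcal G$ is mixing [BO, §2], so the inner integral tends to $1/\kappa$ as $g\to\infty$. Let $B\to\infty$, then shrink the support of $\psi$ using (6), and finally let $\epsilon\to0$. We obtain $\mathsf N(B)\sim\mathcal V(B)/\kappa$.

The set $U(\mathfrak o)\cap X_f$ is a finite union of $\Gamma$-orbits, by the Borel–Harish-Chandra theorem for closed orbits [PR, Theorem 5.8]. Stabilizers are finite, and $H([f\circ\gamma])$ is a constant multiple of $H_f(\gamma)$. Summing over representatives of the orbits proves (a).

**Step 4: the error term.** Now let $F=\mathbb Q$ and $S=\{\infty\}$. Then $\kappa=\zeta(2)\cdots\zeta(m)$ by Minkowski's formula. For $\tau\ge0$, singular value coordinates give
$$d\mu_\tau=\mathrm{const}\cdot\prod_{i<j}(\sigma_i^2-\sigma_j^2)\,dk\,dk'\,dt_1\cdots dt_{m-1},\qquad\sigma_m=\frac{\tau}{\sigma_1\cdots\sigma_{m-1}},$$
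with $k,k'\in\mathrm{SO}(m)$. Below, $A$ denotes a sufficiently large constant.

Suppose $\tau\le e^{-A\rho}$. On $\{R\le\rho\}$, both this density and $\|f\circ h\|$ differ from their values at $\tau=0$ by $O(\tau e^{A\rho})$. Using Proposition 6 and $W(0,r)=r^\alpha W(0,1)$, we get
$$W(\tau,1)-W(0,1)\ll e^{-\rho/4}+\tau e^{2A\rho}.$$
Take $\rho$ to be a small multiple of $\log(1/\tau)$. By (2), $\mathcal V(B)=W(0,1)B^\alpha(1+O(B^{-\theta}))$ for some $\theta>0$.

Now choose $\phi$ and $\psi$ smooth, at scales $\epsilon$ and $T^{-2}$ respectively. For $u$ in the support of $\psi$, the ratio $H_f(ug)/H_f(g)$ in Step 2 is $1+O(T^{-1})$. So the quotient in (6) is $O(T^{-1/(4d)}+B^{-\theta})$.

After decreasing $\theta$, exponential mixing [KM, §3] says that the inner integral in Step 3 is $1/\kappa+O((T/\epsilon)^A\|g\|^{-d\theta})$. Since $\|g\|^d\gg\|f\circ g\|$, the total relative error is
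$$\ll\epsilon+\epsilon^{-A}T^{-1/(4d)}+(T/\epsilon)^AB^{-\theta}.$$
Take $T$ to be a small power of $B$, and $1/\epsilon$ a much smaller power. This proves (b). ∎

## 6. Proof of Theorem 3(a)

The constants in §3 depend on $f$. To remove this dependence we construct auxiliary polynomials, using a form of Viehweg's fibre product trick, and then apply the product formula.

For a local field $\Bbbk$ and $h\in G(\Bbbk)$, put
$$\ell(h)=\frac{\|h\|^m}{|\det h|},\qquad \omega(f,h)=\frac{\|f\circ h\|}{|\det h|^{d/m}}.$$
Haar measure on $G(\Bbbk)$ is $dg=\ell^m\,d\nu$, where $\nu$ has continuous positive density on $Q(\Bbbk)$. Fix a rational $\eta\in(0,1/(8m))$ and define
$$Z(f)=\int_{G(\Bbbk)}\omega(f,g)^{-\alpha}\ell(g)^{-\eta}\,dg=\int_{Q(\Bbbk)}\Big(\frac{|\det h|}{\|h\|^m}\Big)^{\eta-1}\Big(\frac{\|f\circ h\|}{\|h\|^d}\Big)^{-\alpha}d\nu(h).$$

**Lemma 8.** Let $n$ be a positive multiple of $d$. There is a finite set of homogeneous polynomials $P\in\mathbb Z[V]$ of degree $n\alpha$, with no common zero on $U(\mathbb C)$, such that $|P|Z^n$ is locally integrable on $V(\Bbbk)$ for every $\Bbbk$.

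*Proof.* Let $\mathbf T=\mathbb P(V)\times Q^n$, with coordinates $(f,h_1,\dots,h_n)$. Let $\mathfrak d_i=(\det h_i)$, and let $\mathfrak b_i$ be generated by the coefficients of $f\circ h_i$. Put
$$\mathfrak a=\prod_i\mathfrak d_i^{1-\eta}\mathfrak b_i^{\alpha},\qquad J=\mathcal J(\mathfrak a),\qquad\mathcal M=\mathcal O(n\alpha;0,\dots,0).$$

Fix $x\in U(\mathbb C)$, and let $\mathfrak m$ be the ideal of the fibre $\{x\}\times Q^n$. By Proposition 7 and Fubini's theorem, the restriction of $\mathfrak a$ to this fibre has trivial multiplier ideal. By the restriction theorem [La, §9.5], $J$ is trivial near the fibre.

The ideal $J'=\mathcal J(\mathfrak m^{N-1}\mathfrak a)$ equals $J$ away from the fibre, and it is contained in $\mathcal J(\mathfrak m^{N-1})=\mathfrak m$. So its zero scheme is the disjoint union of the zero scheme of $J$ and a thickening of the fibre.

The ideals $\mathfrak m$, $\mathfrak d_i$ and $\mathfrak b_i$ are generated in bidegrees $(1,0)$, $(0,m)$ and $(1,d)$ in $(f,h_i)$. Subtracting the weighted sum of these degrees from $\mathcal M-K_{\mathbf T}$ leaves the ample class $(1;\eta m,\dots,\eta m)$. Nadel vanishing [La, §9.4] therefore gives $H^1(\mathbf T,\mathcal M\otimes J')=0$.

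Hence some section of $\mathcal M$ lies in $J$ and is nonzero on the fibre. Sections of $\mathcal M$ are polynomials of degree $n\alpha$ in $f$ alone. The space $H^0(\mathcal M\otimes J)$ is defined over $\mathbb Q$ and does not depend on $x$. We take a basis with integer coefficients.

Let $P$ be in this basis. Pull back the integral of $|P|Z^n$ over $\mathbb P(V)(\Bbbk)$, written as an integral over $\mathbf T(\Bbbk)$, to a log resolution of $\mathfrak a$ defined over $\mathbb Q$. Since $P\in J$, the integrand, including the Jacobian, is locally $\ll\prod|z_j|^{e_j}$ with all $e_j>-1$. So the integral converges. As $|P|Z^n$ is homogeneous of degree $0$, it is locally integrable on $V(\Bbbk)$. ∎

We now prove Theorem 3(a). Enlarge $S$ so that $\mathfrak o$ is principal. Moving $f$ within its orbit, we may assume $H([f])\le B$. Scale $f$ to be a primitive vector of $V(\mathfrak o)$. Then for $\gamma\in G(\mathfrak o)$,
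$$H([f\circ\gamma])=\prod_{v\in S}\omega_v(f,\gamma).$$

**A polynomial bound for $\gamma$.** The coordinate ring of $U$ is generated by the monomials of degree $\deg\Delta$ divided by $\Delta$. At a point of height at most $B$, these have absolute value $\ll B^{\deg\Delta}$ at each place, by the product formula. By (F1), the functions $h_{ij}^m/\det h$ are integral over the coordinate ring of $U\times U$. Hence every counted $\gamma$ satisfies $\ell_v(\gamma)\le B^{O(1)}$ for $v\in S$.

Fix a compact neighbourhood $\mathcal N$ of $1$ in $\prod_{v\in S}G(F_v)$ whose translates $\gamma\mathcal N$, for $\gamma\in G(\mathfrak o)$, are disjoint. There is a constant $C$, independent of $f,B,\eta,n$, such that $\ell_v\le B^C$ on $\gamma\mathcal N$ for every counted $\gamma$. On these sets we also have $\prod_v\omega_v\ll B$.

Let $Z_v^B(f)$ be the integral $Z(f)$ over $F_v$, restricted to $\{\ell\le B^C\}$. Integrating over the disjoint sets $\gamma\mathcal N$ gives
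$$\#\{\gamma:\ H([f\circ\gamma])\le B\}\ll B^{\alpha+sC\eta}\prod_{v\in S}Z_v^B(f).\tag{7}$$

**A pointwise bound.** We claim that for each $P$ in Lemma 8 and each $v\in S$,
$$|P(f)|_v\,Z_v^B(f)^n\ll B^{dCN},\tag{8}$$
uniformly in $f$. The left side is invariant under scaling, so for this claim we may assume $\|f\|_v=1$.

For $h$ with singular values $\sigma_i$ we have
$$\|f\circ h\|\gg|\sigma_m|^d,\qquad\|(f'-f)\circ h\|\ll\|f'-f\|\,|\sigma_1|^d,\qquad|\sigma_1/\sigma_m|\ll\ell(h).$$
Choose $\lambda\in F_v$ with $|\lambda|\asymp B^{-dC}$. If $\|y\|\le1$ and $\ell(h)\le B^C$, these inequalities give $\omega(f+\lambda y,h)\ll\omega(f,h)$. Thus $Z(f+\lambda y)\gg Z_v^B(f)$. By Lemma 8,
$$1\gg|\lambda|^N\,Z_v^B(f)^n\int_{\|y\|\le1}|P(f+\lambda y)|\,dy\gg|\lambda|^N\,Z_v^B(f)^n\,|P(f)|.$$
The last step uses $\int_{\|y\|\le1}|p(y)|\,dy\gg|p(0)|$ for polynomials $p$ of bounded degree, which holds by compactness and homogeneity. This proves (8).

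**Conclusion.** Choose $P$ with $P(f)\ne0$. Since $P(f)\in\mathfrak o$, the product formula gives $\prod_{v\in S}|P(f)|_v\ge1$. By (7) and (8), the count is
$$\ll_{\eta,n}B^{\alpha+sC(\eta+dN/n)}.$$
Take $\eta$ small and $n$ large. ∎

## 7. The complement of the discriminant

Let $V^\circ=\{\Delta\ne0\}\subset V$. To treat all $(m,d)$ at once, we use the $\mathrm{GL}_m$-equivariant family of smooth hypersurfaces
$$\mathcal X_f=\{f(x)+y_1^d+y_2^d+y_3^d=0\}\subset\mathbb P^{m+2},\qquad f\in V^\circ.$$

**Lemma 9.** The kernel of the derivative of the period map of $H^{m+1}(\mathcal X_f)$ is the tangent space to the $\mathrm{GL}_m$-orbit of $f$. The stabilizer of $f$ in $\mathrm{SL}_m$ acts faithfully on $H^{m+1}(\mathcal X_f)$.

*Proof.* We use Griffiths' description of the cohomology [Vo, Chapter 6]. The Jacobian ring is
$$\mathcal R=\mathbb C[x]/(\partial f)\otimes\mathbb C[y]/(y_1^{d-1},y_2^{d-1},y_3^{d-1}),$$
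with socle degree $(m+3)(d-2)$. The primitive Hodge pieces are the $\mathcal R_e$ with $e\equiv-(m+3)\pmod d$. The derivative of the period map is given by multiplication.

Choose such an $e$ in $[0,d-1]$. Then $e+d\le 5(d-2)\le(m+3)(d-2)$. By Macaulay's theorem, $\mathcal R_d\to\mathrm{Hom}(\mathcal R_e,\mathcal R_{e+d})$ is injective. The kernel of $V\to\mathcal R_d$ is $(\partial f)_d=\mathfrak{gl}_m\cdot f$. This proves the first claim.

Since $3(d-2)\ge d-1$, there is a monomial $y^I$, nonzero in $\mathcal R$, with $1+|I|\equiv-(m+3)\pmod d$. The elements $x_iy^I$ are linearly independent in a Hodge piece. The stabilizer acts on their span as it does on linear forms, hence faithfully. ∎

### Proof of Theorem 3(b)

The lower bound follows from Theorem 2(a). For the upper bound we use the following result.

> **[ELV, Theorem 1.2].** Given a smooth projective family over a quasi-projective $F$-variety, and a cohomological degree, the $S$-integral points of the base of height at most $B$ are covered by $O_\varepsilon(B^\varepsilon)$ geometrically irreducible subvarieties, each lying in a fibre of the period map.

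Enlarge $S$ so that $\mathfrak o$ is principal and the morphism in (F1) is finite and unramified over $\mathfrak o$. Let $r$ bound the size of its geometric fibres.

A point $x\in U(\mathfrak o)$ lifts to $f\in V^\circ(\mathfrak o)$. By the $S$-unit theorem we can arrange that $\|f\|_v\asymp H(x)^{1/s}$ for all $v\in S$. Then $(1:f)\in\mathbb P^N$ has height $\ll H(x)$.

Apply the quoted theorem to $\mathcal X\to V^\circ$. By Lemma 9, each resulting subvariety is tangent to the foliation by $\mathrm{GL}_m$-orbits. These orbits are closed, so each subvariety lies in one orbit. Hence the points of $U(\mathfrak o)$ of height at most $B$ lie in $O(B^\varepsilon)$ geometric $G$-orbits.

We claim that each geometric orbit contains a bounded number of $G(\mathfrak o)$-orbits of integral points; compare [ELV, §3] for $F=\mathbb Q$. For $x,x'\in U(\mathfrak o)$, the transporter from $x$ to $x'$ is finite and unramified over $\mathfrak o$. Its $\bar F$-points are therefore integral, and they are defined over extensions of degree at most $r$ that are unramified outside $S$. By Hermite's theorem, all these extensions lie in one finite Galois extension $F_1/F$.

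Fix $x$. Each $x'$ in its geometric orbit defines a class in $H^1(\mathrm{Gal}(F_1/F),\mathrm{Stab}(x))$, a set of size at most $r^{[F_1:F]}$. Two points with the same class are $G(F)$-equivalent. They are then $G(\mathfrak o)$-equivalent, since points of the transporter are integral. This proves the claim.

So the points of height at most $B$ lie in $O(B^\varepsilon)$ orbits of $G(\mathfrak o)$. By Theorem 3(a), each orbit contributes $O(B^{\alpha+\varepsilon})$ points, with a uniform constant. ∎

### Proof of Theorem 1(b)

We use two further results. Neither is needed for Theorems 1(a), 2 or 3.

> **[Br, Theorem 1.1].** If a complex variety carries a torsion-free integral polarized variation of Hodge structure whose period map has discrete fibres, then the components of its level-$p$ congruence cover are of general type for all large primes $p$.

> **[KP, Theorem 1.2(1)].** Let $Y\to\bar M$ be a surjective morphism of smooth projective varieties with connected fibres. Let $\Theta$ be an snc $\mathbb Q$-divisor with coefficients in $[0,1]$. If $K_Y+\Theta$ is big on the generic fibre, then $\kappa(K_Y+\Theta)\ge\dim Y-\dim\bar M+\kappa(\bar M)$.

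The affine variety $\{\Delta=1\}\subset V$ is finite étale over $U$. Let $U'$ be a connected component of its finite étale cover parametrizing bases of $H^{m+1}(\mathcal X_f,\mathbb Z/3)$. The group $\mathrm{SL}_m$ acts on $U'$.

An element fixing a point of $U'$ acts on the lattice $H^{m+1}(\mathcal X_f,\mathbb Z)$ with finite order, and trivially modulo $3$. By Minkowski's lemma it acts trivially, so by Lemma 9 it is the identity. The action is therefore free. By Luna's slice theorem, $U'\to M=U'/\mathrm{SL}_m$ is a principal bundle over a smooth affine variety.

The variation of primitive Hodge structure descends to $M$, and its period map is immersive by Lemma 9. By [Br], after replacing $M$ and $U'$ by finite étale covers, we may assume that $M$ is of general type. Choose a smooth projective compactification $\bar M$ of $M$. Choose an snc compactification $(Y,D_Y)$ of $U'$ that maps to $\bar M$ and to a log resolution of $(\mathbb P(V),\Delta)$. By (F2) we may compute $a(L,\Delta)$ on $Y$.

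A general fibre of $Y\to\bar M$ is an snc compactification of $\mathrm{SL}_m$, which is a finite étale cover of an orbit in $U$. The class $L$ is big on this fibre. By Theorem 1(a) and (F2), the restriction of $K_Y+D_Y+tL$ to the fibre is big for $t>\alpha$, and is not pseudoeffective for $t<\alpha$. A pseudoeffective class stays pseudoeffective on a very general fibre, so $a(L,\Delta)\ge\alpha$.

Let $t>\alpha$ be rational. Since $L$ is base point free, we can choose an effective $A\sim_{\mathbb Q}tL$ such that $D_Y+A$ is snc with coefficients at most $1$. By [KP], $K_Y+D_Y+A$ is big. Hence $a(L,\Delta)\le\alpha$. ∎
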